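# Blow-up for the Córdoba–Córdoba–Fontelos equation at and beyond dissipation order 1/2

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider the Córdoba–Córdoba–Fontelos equation on the line,

$$\theta_t+(H\theta)\,\theta_x+\nu\Lambda^\gamma\theta=0,\qquad Hf(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(y)}{y-x}\,dy,\qquad \Lambda=-H\partial_x. \tag{1}$$

**Known results.** Smooth solutions can blow up when $\nu=0$ [1]. For $\nu>0$ they are global if $\gamma\ge1$ [1, 2], and they can blow up if $\gamma<1/2$ (Li–Rodrigo [3]; see also [4, 5]).

The range $1/2\le\gamma<1$ was posed as an open problem by Kiselev [4] and was still listed as open in October 2026 [6]. Silvestre and Vicol [5] conjectured global regularity throughout this range. They also conjectured that vanishing viscosity solutions satisfy a $C^{1/2}$ bound and a lower bound on $\Lambda\theta$.

In the other direction, numerically computed unstable self-similar profiles suggest blow-up for $\gamma$ up to about $0.62$ [7] and $0.68$ [8]. A computer-assisted proof for the first profile is announced in [8] as being in preparation. To my knowledge it has not appeared.

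**New results.**

**Theorem A.** There is $\alpha\in(0,1/2)$ with the following property. For every $\nu\ge0$ and $0<\gamma<1-\alpha$, there is a nonnegative $\theta_0\in C_c^\infty(\mathbb R)$ whose solution of (1) is smooth on a finite interval $[0,T)$ and satisfies, as $t\uparrow T$,

$$\|\theta_x(t)\|_\infty\asymp\frac1{T-t},\qquad \min\Lambda\theta(t)\le-\frac c{T-t},\qquad [\theta(t)]_{C^\beta}\to\infty\quad(\alpha<\beta\le1).$$

Thus blow-up occurs at $\gamma=1/2$ and on an interval above it, and the global regularity conjecture is false. The case $\nu=0$ disproves the other two conjectures for general data, since vanishing viscosity limits agree with the smooth solution on $[0,T)$. The data are not even, the number $\alpha$ is not explicit, and the range $1-\alpha\le\gamma<1$ is not decided here.

Inviscid self-similar solutions $(T-t)^\lambda\Theta(x/(T-t)^{1+\lambda})$ correspond, up to a moving frame, to solutions of

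$$V\Theta'=\lambda\Theta,\qquad V'=1+\lambda+H\Theta'. \tag{2}$$

The numerical work [7, 8] gives three even profiles. We construct an infinite family of a different kind. Let $\mu\approx0.649$ be the positive root of $2\mu=\coth(\pi\mu/2)$.

**Theorem B.** There is $C>0$ such that, for every large integer $n$, (2) has a $C^\infty$ solution with $\Theta'>0$ and

$$\lambda=\lambda_n=1+(-1)^n(C+o(1))\,e^{-\pi n/(2\mu)}.$$

The function $V$ has exactly one zero, at which $V'=\lambda$. With $\alpha=\lambda/(1+\lambda)$ and $0\le j\le4$,

$$|\Theta^{(j)}|\lesssim\langle x\rangle^{\alpha-j},\qquad |\partial^j(V-(1+\lambda)x)|\lesssim\langle x\rangle^{3/5-j}. \tag{3}$$

Odd $n$ gives $\alpha<1/2$. The proofs use no computer assistance.

**Method.** The construction resembles that of Hoang and Radosz [9]: take an explicit singular solution with vorticity $|x|^{-1/2}$, regularize it at a small scale, and control the solution on all intermediate scales by powers on either side of $1/2$. Here the singular solution of (2) is

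$$\lambda=1,\qquad\Theta_0=\operatorname{sgn}(x)\sqrt{|x|}-\tfrac12,\qquad V_0=2x-\sqrt{|x|},$$

and the two powers are $2/5$ and $3/5$. The kernel of $H$ changes sign, so three Liouville theorems replace the pointwise barriers of [9].

We regularize the cusp by a traveling wave. Its tail oscillates in $\log|x|$, which forces $\lambda$ to oscillate around $1$. This mechanism is known for almost-highest water waves [10] and supercritical heat equations [11]. The passage from Theorem B to Theorem A follows the finite-codimension strategy of [12].

## 2. Preliminaries

Write $D=x\partial_x$, $H_0\psi=\int_0^xH\psi'$ and $\omega_0=1/(2\sqrt{|x|})$. We use $H(xf)=xHf+\frac1\pi\int f$. We also use, for $f\in L^2$,

$$\int_0^\infty fHf=\pm\frac1\pi\int_0^\infty\!\!\int_0^\infty\frac{f(x)f(y)}{x+y}\,dx\,dy, \tag{4}$$

with $+$ for odd $f$ and $-$ for even $f$. The double integral is positive unless $f=0$.

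On $(0,\infty)$ let $\hat f(p)=\int_0^\infty f x^{-p}\,dx/x$ and $L^2_\sigma=x^\sigma L^2(dx/x)$. For $0<\operatorname{Re}p<1$, the classical Mellin symbol of $H_0$ is $-\cot(\pi p/2)$ on odd functions and $\tan(\pi p/2)$ on even functions. So $D-\frac12H_0$ has symbols

$$S_o(p)=p+\tfrac12\cot\tfrac{\pi p}2,\qquad S_e(p)=p-\tfrac12\tan\tfrac{\pi p}2.$$

Write $f\in[a,b]$ if $f1_{x<1}\in L^2_\sigma$ for all $\sigma<a$ and $f1_{x>1}\in L^2_\sigma$ for all $\sigma>b$. This means roughly size $x^a$ at $0$ and size $x^b$ at $\infty$.

Let $K$ be holomorphic in an open vertical strip and bounded on closed substrips. By Plancherel's and Cauchy's theorems, $K(D)$ acts boundedly and consistently on the corresponding spaces $L^2_\sigma$, hence on their sums. Such operators compose by multiplying symbols. They preserve $[a,b]$ whenever $a$ and $b$ lie in the strip.

**Lemma 1.** The zeros of $S_o$ in $|\operatorname{Re}p|\le1$ are $\pm i\mu$, and they are simple. For $0<\operatorname{Re}p<1$ we have $\operatorname{Re}S_o>0$ and $S_e(p)=-p(4p^2-1)s(p)$ with $\operatorname{Re}s>0$.

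*Proof.* Let $z=\pi p/2$. Then

$$2S_o/z=4/\pi+\sum_{j\in\mathbb Z}(z^2-j^2\pi^2)^{-1},$$

which can vanish only if $z^2$ is real. It is positive for real $0<|z|\le\pi/2$. For $z=iy$, $y>0$, it equals $4/\pi-\coth(y)/y$, which has one simple zero. Also $\operatorname{Re}\cot z>0$ for $0<\operatorname{Re}z<\pi/2$.

With $a_j=(j-\frac12)\pi$,

$$-\frac{2S_e}z=\frac{\tan z}z-\frac4\pi=\Big(z^2-\frac{\pi^2}{16}\Big)\sum_{j\ge1}\frac2{(a_j^2-\pi^2/16)(a_j^2-z^2)},$$

and each summand has positive real part. ∎

## 3. The traveling wave

Traveling waves for this equation were constructed by Huang, Tong and Wang [13], who also observed them numerically as inner profiles. We need finer information, so we give a separate construction.

**Proposition 2.** There is a smooth even $\omega>0$, with $\omega'<0$ for $x>0$, such that $v=1/(2\omega)$ satisfies $v'=-H\omega$ and $v(0)=1$. As $x\to+\infty$,

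$$W(x):=\int_0^x\omega=\sqrt x+\operatorname{Re}(B_0x^{i\mu})+O(x^{-1/4}),\qquad B_0\ne0. \tag{5}$$

The expansion remains valid after applying any power of $D$.

*Proof.* **Step 1: existence.** Let $\mathcal M$ be the set of probability measures $m$ on $[0,\infty)$ whose moments satisfy $m_2=1$ and $m_4\le2$. It is convex and weakly compact. Hölder's inequality gives $m_3\le m_4^{1/2}$ and $m_1\ge m_4^{-1/2}$. Put

$$v_m(x)=1+\frac1{m_1}\int\frac{\log(1+r^2x^2)}r\,dm(r).$$

This is a complete Bernstein function of $x^2$. The reciprocal of such a function is a Stieltjes function [14, Theorem 7.3]. Hence $1/v_m=\int(1+r^2x^2)^{-1}d\tilde m$ for a unique probability measure $\tilde m$.

Expanding at $x=0$ gives $\tilde m_2=1$ and

$$\tilde m_4=1+\frac{m_3}{2m_1}\le1+\frac{m_4}2\le2.$$

So $m\mapsto\tilde m$ maps $\mathcal M$ to itself. It is continuous by uniqueness of the representation, and the Schauder–Tychonoff theorem gives a fixed point. After dilating $x$, we obtain a probability measure $m$ with

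$$\omega=\frac1{2v}=\frac12\int\frac{dm}{1+r^2x^2},\qquad v=1+\frac14\int\frac{\log(1+r^2x^2)}r\,dm.$$

Then $v'=-H\omega$. Since $v\to\infty$, we have $m(\{0\})=0$.

**Step 2: size.** Extend $v=v_1+iv_2$ holomorphically to $z=x+iy$, $x>0$. For $y>0$ we have $v_2>0$ and

$$v'=-F+\frac i{2v},\qquad F(z)=-\frac12\int\frac{dm}{rz+i}.$$

Here $\operatorname{Im}F>0$ and $|\operatorname{Re}F|\le Cx$. Thus

$$\partial_yv_1=\operatorname{Im}F-\frac{v_1}{2|v|^2},\qquad \partial_yv_2=-\operatorname{Re}F+\frac{v_2}{2|v|^2}\le Cx+\frac1{2v_2}.$$

The first equation and reflection give $\operatorname{Re}v>0$ in the right half-plane. The Schwarz–Pick lemma then gives $xv'\le v$, so

$$x\omega\text{ is nondecreasing on }(0,\infty). \tag{6}$$

The second equation gives $v_2\le\sqrt y+Cxy$. Letting $x\downarrow0$ and using Fatou's lemma, we get $\int_{r>1/y}dm/r\lesssim\sqrt y$. Summing dyadically gives $m([0,r])\lesssim\sqrt r$.

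Therefore $\omega+|v'|\lesssim|x|^{-1/2}$, and so $\omega\asymp\langle x\rangle^{-1/2}$. The representation gives $|D^j\omega|\lesssim_j\omega$. Smoothness at $0$ follows by bootstrapping $v'=-H\omega$.

**Step 3: convergence.** Put $G=\omega/\omega_0-1$ and $\xi=\omega-\omega_0$. For $x>0$ we have $v=\sqrt x/(1+G)$ and $H\xi=(\sqrt x-v)'$. Hence

$$\xi H\xi=\frac{G^2}{4x(1+G)}+\frac{GG'}{2(1+G)^2}.$$

On $x\ge1$ the last term is the derivative of a bounded function.

Let $\chi$ be a standard even cutoff, equal to $1$ for $2\le|x|\le L$ and supported in $1\le|x|\le2L$. By (4),

$$\int_0^\infty\chi^2\xi H\xi\le\int_0^\infty\chi\xi\,[\chi,H]\xi\lesssim\iint\frac{|\chi(e^\tau)-\chi(e^{\tau'})|}{\sinh(|\tau-\tau'|/2)}\,d\tau\,d\tau'\lesssim1,$$

uniformly in $L$. So $\int_1^\infty G^2dx/x<\infty$. Since $DG$ is bounded, $G\to0$.

**Step 4: expansion.** Let $\Delta=W-\sqrt x$, extended oddly. Then $D\Delta=\sqrt x\,G/2$ and $H_0\Delta=1+\sqrt x-v$. Therefore

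$$S_o(D)\Delta=R:=\tfrac12(vG^2-1), \tag{7}$$

and $R=O(\sqrt x)$ at $0$. Equivalently,

$$G=K(D)\Big(\frac{G^2}{1+G}-x^{-1/2}\Big),\qquad K(p)=\frac{p+1/2}{S_o(p+1/2)}.$$

By Lemma 1, $K$ is bounded for $-0.45\le\operatorname{Re}p\le0$. For large $L$, the function $G_+=G1_{x>L}\in L^2_0$ thus satisfies

$$G_+=1_{x>L}K(D)(aG_+)+h,$$

where $a=1_{x>L}G/(1+G)$ is uniformly small and $h\in L^2_0\cap L^2_{-0.45}$. The Neumann series converges in both spaces, so $G_+\in L^2_{-0.45}$. Interpolating with the bounded higher derivatives gives $D^jG=O(x^{-2/5})$ for all $j$.

Hence $D^jR=O(x^{-3/10})$ at infinity for $j\ge1$. So $\widehat{DR}$ is holomorphic in $-3/10<\operatorname{Re}p<1/2$ and decays rapidly on vertical lines. By (7), $\Delta$ is the inverse Mellin transform of $\widehat{DR}(p)/(pS_o(p))$ on $\operatorname{Re}p=1/4$. The denominator is regular and nonzero at $p=0$. Moving the contour to $\operatorname{Re}p=-1/4$ crosses only the poles $\pm i\mu$ and gives the expansion (5).

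**Step 5: $B_0\neq0$.** Suppose $B_0=0$. Then $G=O(x^{-3/4})$ and $DR=O(x^{-1})$. Moving the contour further gives $\Delta=O(x^{-3/4})$, with all $D$-derivatives.

Put $q=2\omega^2$ and

$$Z=(2D-1)W,\qquad\eta=Z',\qquad\varphi=v-2xv'.$$

Then $\eta=q\varphi$ and $H\eta=\varphi'$. Also $\eta$ is even, $\eta=O(|x|^{-7/4})$, and $\int\eta=0$. So $\zeta=x\eta$ is an odd $L^2$ function with $H\zeta=x\varphi'$. By (6),

$$\int_0^\infty\zeta H\zeta=-\frac12\int_0^\infty(x^2q)'\varphi^2\le0.$$

By (4), $\zeta=0$. This contradicts $\eta(0)=\omega(0)>0$. ∎

We keep the notation $Z=(2D-1)W$. This function is odd, and

$$Z=\operatorname{Re}(Bx^{i\mu})+O(x^{-1/4}),\qquad B=(2i\mu-1)B_0\ne0. \tag{8}$$

**Lemma 3 (inner Liouville theorem).** Let $\eta\in H^2(\mathbb R)$ and $\varphi$ satisfy $|\eta|\lesssim\langle x\rangle^{-3/5}$, $v\eta=\omega\varphi$ and $\varphi'=H\eta$. If $\eta(0)=\eta'(0)=0$, then $\eta=\varphi=0$.

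*Proof.* We have $\eta=q\varphi$ with $q=2\omega^2$, so $\varphi(0)=\varphi'(0)=0$. Let $\zeta=\eta/x$. Since $H\eta(0)=0$, we have $H\eta=xH\zeta$. Hence $\int\zeta H\eta=\int\eta H\zeta=-\int\zeta H\eta$, and

$$0=\int\zeta H\eta=\int\frac qx\varphi\varphi'=\frac12\int\Big(\frac q{x^2}-\frac{q'}x\Big)\varphi^2.$$

The weight is positive. ∎

## 4. Linearization at the singular solution

The next lemma is where smoothness across $x=1/4$, the regular zero of $V_0$, is used. Subscripts $e$ and $o$ denote even and odd parts, restricted to $x>0$.

**Lemma 4 (outer Liouville theorem).** There is an integer $N\ge10$ with the following property. Suppose $D^j\psi_e,D^j\psi_o\in[\frac25,\frac35]$ for $j\le N$, and

$$V_0\psi'+\omega_0H_0\psi-\psi+\operatorname{sgn}(x)\operatorname{Re}(b|x|^{i\mu})=k+l\operatorname{sgn}(x)\sqrt{|x|}, \tag{9}$$

with $b\in\mathbb C$ and $k,l\in\mathbb R$. If $b=0$ or $l=0$, then $b=l=0$ and

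$$\psi=-k\operatorname{sgn}(x)\sqrt{|x|}+k'\sqrt{|x|}\quad\text{for some }k'\in\mathbb R.$$

*Proof.* Equation (9) is the system

$$\begin{aligned}(2D-1)\psi_e-x^{-1/2}S_o(D)\psi_o&=k,\\ (2D-1)\psi_o-x^{-1/2}S_e(D)\psi_e&=l\sqrt x-\operatorname{Re}(bx^{i\mu}).\end{aligned} \tag{10}$$

**Step 1: a difference equation.** Define

$$\pi_e(p)=(p-\tfrac12)\big((p-\tfrac12)^2+\mu^2\big),\qquad\pi_o(p)=(p-\tfrac12)^2,$$

except that $\pi_e=p-\frac12$ if $b=0$, and $\pi_o=p-\frac12$ if $l=0$. Put $f_e=\pi_e(D)\psi_e$ and $f_o=\pi_o(D)\psi_o$. We claim that $f_e,f_o\in[\frac9{10},\frac1{10}]$, together with their first $N-3$ $D$-derivatives.

The bound at infinity follows from (10), because the terms containing $S_o,S_e$ lie in $[-\frac1{10},\frac1{10}]$.

For the bound at zero, multiply (10) by $\sqrt x$. Apply $\pi_o(D)$ to the first equation and $\pi_e(D)/(D-\frac12)$ to the second. This removes the terms $\sqrt x$ and $x^{1/2\pm i\mu}$, and gives

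$$S_o(D)f_o\in[\tfrac9{10},\tfrac35],\qquad\frac{S_e(D)}{D-1/2}f_e\in[\tfrac9{10},\tfrac35].$$

By Lemma 1, both symbols have bounded inverses on closed substrips of $0<\operatorname{Re}p<1$. This proves the claim.

Thus $M_e=\hat f_e/\pi_e$ and $M_o=\hat f_o/\pi_o$ are meromorphic near the strip $\Sigma=\{\frac14\le\operatorname{Re}p\le\frac34\}$. The operator $(\pi_e\pi_o)(D)\,(\pi_e\pi_o)(D+\frac12)$ annihilates the right sides of (10). Apply it, take Mellin transforms, and divide by its symbol. On $\operatorname{Re}p=\frac14$ we obtain

$$(2p-1)M_e(p)=(S_oM_o)(p+\tfrac12),\qquad(2p-1)M_o(p)=(S_eM_e)(p+\tfrac12). \tag{11}$$

So $P=(2p-1)^2M_eM_o$ satisfies

$$P(p)=\mathcal R(p)P(p+\tfrac12),\qquad\mathcal R(p)=\frac{(S_oS_e)(p+\frac12)}{4p^2}.$$

In $\Sigma$ we have $P=O(|p|^{6-2N})$ at infinity. The only possible poles are simple ones at $\frac12\pm i\mu$ (if $b\ne0$) and at $\frac12$ (if $l\ne0$).

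**Step 2: factorization.** On $\operatorname{Re}p=\frac14$ we have $4\mathcal R=1+O(1/|p|)$. Let $p$ move up this line and apply Lemma 1.

- The argument of $S_o(p+\frac12)$ increases by $\pi$.
- The argument of $S_e(p+\frac12)$ increases by $3\pi$. Indeed, $s$ has positive real part and its argument tends to $0$ at both ends.
- The argument of $p^2$ increases by $2\pi$.

So $\mathcal R$ has winding number $1$, while $(p-\frac12)/p$ has winding number $-1$. Hence

$$h(p)=\log\frac{4\mathcal R(p)(p-\frac12)}p$$

has a branch that is holomorphic in a thin strip around the line and is $O(1/|p|)$ at both ends. For $p$ in the interior of $\Sigma$, set

$$\Gamma(p)=-i\int_{1/4-i\infty}^{1/4+i\infty}h(z)\big[\cot2\pi(z-p)-\cot2\pi z\big]\,dz.$$

Small shifts of the contour extend $\Gamma$ to $\Sigma$, and the residue at $z=p$ gives $\Gamma(p+\frac12)-\Gamma(p)=h(p)$ on $\operatorname{Re}p=\frac14$. The bracket is bounded away from its poles and decays exponentially in $|\operatorname{Im}z|-|\operatorname{Im}p|$. Therefore $|\Gamma(p)|\le C_0\log(2+|p|)$ with an absolute constant $C_0$. Fix $N\ge C_0+10$.

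**Step 3: counting zeros.** The function

$$Q(p)=(p-\tfrac12)\,16^{-p}e^{\Gamma(p)}P(p)$$

takes the same values on the two edges of $\Sigma$ and tends to $0$ at both ends. It is therefore a rational function of $e^{4\pi ip}$ that vanishes at $0$ and $\infty$.

If $b=0$, it has no poles. If $l=0$, it has at most two poles and a third zero, at $p=\frac12$. In both cases $Q\equiv0$, and (11) gives $M_e=M_o=0$.

Hence $\psi_e=k'\sqrt x+\operatorname{Re}(b'x^{1/2+i\mu})$ and $\psi_o=(k_1+k_2\log x)\sqrt x$. Since $S_o(\frac12)=1$, the first equation of (10) gives $b'=k_2=0$ and $k_1=-k$. Since $S_e(\frac12)=0$, the second gives $b=l=0$. ∎

## 5. Proof of Theorem B

### 5.1 Setup

For small $\varepsilon>0$ put

$$W_\varepsilon=\varepsilon W(x/\varepsilon^2),\quad\omega_\varepsilon=W_\varepsilon',\quad v_\varepsilon=\varepsilon v(x/\varepsilon^2),\quad V_\varepsilon=2x-v_\varepsilon,\quad Z_\varepsilon=Z(x/\varepsilon^2).$$

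Let $\rho=(\varepsilon^4+x^2)^{1/2}$. The function $V_\varepsilon$ has a unique zero $x_\varepsilon$, with $x_\varepsilon\to\frac14$ and $V_\varepsilon'(x_\varepsilon)\to1$. Outside any fixed neighborhood of $\frac14$, $|V_\varepsilon|\asymp\rho^{1/2}+\rho$. Implicit constants in §§5.1–5.3 are independent of $\varepsilon$.

For $U=(\eta,c,k)$, with $c,k\in\mathbb R$, write $\varphi=c+\int_0^xH\eta$ and $\psi=k+\int_0^x\eta$. We seek

$$\lambda=1+\ell,\qquad\Theta=W_\varepsilon-\tfrac12+\psi,\qquad V=V_\varepsilon+\ell x+\varphi.$$

The second equation of (2) then holds. The first becomes

$$LU:=V_\varepsilon\eta+\omega_\varepsilon\varphi-\psi=F_0+\mathcal N(U), \tag{12}$$

where

$$F_0=-\varepsilon(1+\tfrac\ell2)Z_\varepsilon+\tfrac\ell2(W_\varepsilon-1),\qquad\mathcal N(U)=\ell\psi-(\varphi+\ell x)\eta.$$

We use the norms

$$\|f\|_{j,w}=\sup_{a\in\mathbb R}w(a)^{-1}\|f(a+\rho(a)\,\cdot)\|_{H^j(-1/2,1/2)}$$

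with the weights

$$w_0=\rho^{-3/5}+\rho^{-1/5},\qquad w_1=\rho^{-3/5}+\rho^{-2/5},\qquad w_2=\rho^{-1/10}+\rho^{3/5}.$$

The operator $H$ is bounded in $\|\cdot\|_{j,w}$ for $w=w_0,w_1$. For the part of $f$ near $a$, this is $H^j$ boundedness. For the rest, it follows from $\int_{|y|<r}w\lesssim rw(r)$ and $\int_{|y|>r}w/|y|\lesssim w(r)$, valid for $r\ge\varepsilon^2$.

With $N$ from Lemma 4, define Banach spaces $\mathbb Y$ and $\mathbb X$ by

$$\|f\|_{\mathbb Y}=\|f\|_{N+1,w_2},\qquad\|U\|=\|\eta\|_{N,w_1}+\|V_\varepsilon\eta\|_{\mathbb Y}+\varepsilon^{-4/5}|c|+|k|.$$

Then $\|\varphi\|_{N+1,\rho w_1}\lesssim\|U\|$, and $L:\mathbb X\to\mathbb Y$ is bounded.

### 5.2 The linear problem

**Lemma 5.** Let $|U|_*=\|\eta\|_{0,w_0}+\varepsilon^{-4/5}|c|+|k|$. Then $\|U\|\lesssim\|LU\|_{\mathbb Y}+|U|_*$, and $L$ is Fredholm of index $1$.

*Proof.* We prove the estimate for all the operators $L_tU=V_\varepsilon\eta+t\omega_\varepsilon\varphi+(1-2t)\psi$, $0\le t\le1$. Normalize $\|L_tU\|_{\mathbb Y}+|U|_*=1$. On $|x|\ge1$,

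$$2D\psi+(1-2t)\psi=L_tU+v_\varepsilon\eta-t\omega_\varepsilon\varphi.$$

The right side has dyadic $L^2$ averages $O(|x|^{3/5})$, and homogeneous solutions grow at most like $|x|^{1/2}$. Integrating from $\pm1$ gives $\|\eta\|_{0,w_1}\lesssim1$.

Suppose $\|\eta\|_{j-1,w_1}\lesssim1$ with $1\le j\le N$. The equation bounds $\|V_\varepsilon\eta\|_{j,w_2}$, which controls $h=\eta^{(j)}$ away from $\frac14$. Near $\frac14$, differentiating $j+1$ times shows that

$$V_\varepsilon h'+\big((j+1)V_\varepsilon'+1-2t\big)h+t\omega_\varepsilon Hh$$

is bounded in $L^2$. Multiply by $\chi^2h$, where $\chi$ is a cutoff near $\frac14$, and integrate by parts.

- The coefficient of $\chi^2h^2$ is $(j+\frac12)V_\varepsilon'+1-2t\ge\frac14$.
- Terms containing $\chi'$ are already controlled.
- In the Hilbert term, the part of $\eta$ away from $\operatorname{supp}\chi$ contributes a bounded smooth function to $Hh$. By antisymmetry, the local part gives a quadratic form with the smooth kernel $(a(x)-a(y))/(2\pi(y-x))$, where $a=\chi^2\omega_\varepsilon$. Moving all derivatives onto this kernel bounds the form by a constant.

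So $\|\eta\|_{j,w_1}\lesssim1$. After the step $j=N$, the equation bounds $\|V_\varepsilon\eta\|_{\mathbb Y}$. This proves the estimate.

For fixed $\varepsilon$, the norm $|\cdot|_*$ is compact relative to $\|\cdot\|$. So the $L_t$ are semi-Fredholm and have a common index. The equation $L_0U=V_\varepsilon\psi'+\psi=f$ has the unique admissible solution

$$\psi=\int_0^\infty e^{-s}f\circ\Phi_{-s}\,ds,$$

where $\Phi$ is the flow of $V_\varepsilon$. Indeed, the backward flow contracts exponentially to $x_\varepsilon$, so this formula preserves $H^{N+1}_{\rm loc}$ and the growth bound. Nonzero homogeneous solutions are unbounded at $x_\varepsilon$. The parameter $c$ is free, so the index is $1$. ∎

For $b\in\mathbb C$ let $g_b=(x/\rho)\operatorname{Re}(b\rho^{i\mu})$. Fix an even $\chi\in C_c^\infty$ equal to $1$ near $0$, and define

$$Ef=\int\chi\,\frac{\omega_\varepsilon'}{\omega_\varepsilon}\,f,\qquad\|f\|_E=\|f\|_{\mathbb Y}+|Ef|.$$

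By (5), the odd function $\omega_\varepsilon'/\omega_\varepsilon$ equals $-x/(2\rho^2)+O(\varepsilon\rho^{-3/2})$. By (8), $Z_\varepsilon=g_{B\varepsilon^{-2i\mu}}+O((\varepsilon^2/\rho)^{1/4})$. Since $x^{i\mu-1}$ has a bounded primitive, we get

$$\|f\|_E\lesssim\varepsilon^{-1/5}\|f\|_{\mathbb Y},\qquad\|g_b\|_E\lesssim|b|,\qquad\|Z_\varepsilon\|_E+\|W_\varepsilon-1\|_E\lesssim1. \tag{13}$$

Let $\mathbb X_0=\{U\in\mathbb X:\eta(0)=\eta'(0)=0\}$.

**Proposition 6.** For small $\varepsilon$, the map $(U,b)\mapsto(f,d)=(LU+g_b,\varphi(x_\varepsilon))$ is a real-linear bijection from $\mathbb X_0\times\mathbb C$ to $\mathbb Y\times\mathbb R$, and

$$\|U\|+|b|\lesssim\|f\|_E+|d|.$$

*Proof.* The index is $1-2+2-1=0$, so it suffices to prove the estimate. Suppose that along a sequence $\varepsilon\to0$ we have $\|U\|+|b|=1$ and $\|f\|_E+|d|\to0$. We pass to subsequences freely. In each limit below, local compactness and the integrability of the weights let us pass to the limit in $H\eta$ and in the primitives.

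*Outer scale.* We have $c\to0$, and $b$, $k$ and $\eta$ converge, the last locally on $\mathbb R\setminus\{0\}$. The limit $\bar\psi$ of $\int_0^x\eta$ solves (9) with $l=0$. By Lemma 4, $b\to0$ and

$$\bar\psi=-\bar k\operatorname{sgn}(x)\sqrt{|x|}+k'\sqrt{|x|},\qquad\bar\varphi=\bar k\sqrt{|x|}+k'\operatorname{sgn}(x)\sqrt{|x|}.$$

We use $E$ to show that $k'=0$. Since $v_\varepsilon\omega_\varepsilon'/\omega_\varepsilon=H\omega_\varepsilon$,

$$E(LU)=E\Big(2x\eta-\int_0^x\eta\Big)-I(\eta,\omega_\varepsilon)-\int\chi'\omega_\varepsilon\varphi,$$

where

$$I(\eta,\omega)=\int\chi(\eta H\omega+\omega H\eta)=\frac1\pi\iint\frac{\chi(x)-\chi(y)}{y-x}\eta(x)\omega(y)\,dx\,dy.$$

The left side tends to $0$ by (13). All three terms on the right pass to the limit, with $I$ understood as the double integral. The first tends to $0$, because $(2D-1)\bar\psi=0$. The $\bar k$ mode contributes nothing to the others, by parity.

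For $\eta=(\sqrt{|x|})'$, the functions $H\eta+i\eta$ and $H\omega_0+i\omega_0$ are the boundary values of $(1+i)/(2\sqrt z)$ and $(-1+i)/(2\sqrt z)$. Their product is $-1/(2z)$. Poisson regularization therefore gives

$$I(\eta,\omega_0)=\lim_{y\downarrow0}\int\chi\operatorname{Im}\frac{-1}{2(x+iy)}\,dx=\frac\pi2.$$

Also $-\int\chi'\omega_0\operatorname{sgn}(x)\sqrt{|x|}=1$. Hence $(1-\frac\pi2)k'=0$.

Now $\bar\varphi(\frac14)=0$ gives $\bar k=0$. Thus $k\to0$, and $\eta\to0$ locally away from $0$.

*Inner scale.* The functions $\varepsilon^{6/5}\eta(\varepsilon^2x)$ and $\varepsilon^{-4/5}\varphi(\varepsilon^2x)$ converge locally. Multiplying the equation by $\varepsilon^{1/5}$ shows that their limits satisfy the hypotheses of Lemma 3. So both limits vanish. In particular, $\varepsilon^{-4/5}c\to0$.

*Intermediate scales.* Let $\varepsilon^2\ll r\ll1$, and let $\tilde\psi$ be a limit of $r^{-2/5}\int_0^{rx}\eta$. Multiplying the equation by $r^{1/10}$ gives $S_o(D)\tilde\psi_o=S_e(D)\tilde\psi_e=0$, with $\tilde\psi_o,\tilde\psi_e\in[\frac25,\frac25]$. Both symbols are invertible near $\operatorname{Re}p=\frac25$. So $\tilde\psi=0$, and $r^{3/5}\eta(rx)\to0$ locally away from $0$.

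Finally, $w_1/w_0\to0$ as $|x|\to\infty$, uniformly in $\varepsilon$. Together these statements give $|U|_*\to0$. Lemma 5 then gives $\|U\|\to0$, a contradiction. ∎

### 5.3 The nonlinear problem

Let $\ell=\varepsilon l$, with $l$ in a fixed bounded interval. We first solve

$$LU+g_b=F_0+\mathcal N(U),\qquad\varphi(x_\varepsilon)=-\ell x_\varepsilon,\qquad U\in\mathbb X_0. \tag{14}$$

Under this constraint, $\varphi+\ell x$ vanishes at $x_\varepsilon$. So near $x_\varepsilon$ the top-order term $(\varphi+\ell x)\eta^{(N+1)}$ is controlled by $V_\varepsilon\eta^{(N+1)}$, and no derivative is lost. Since $\rho w_1^2\lesssim\varepsilon^{-1/5}w_2$, (13) gives

$$\|\mathcal N(U)\|_E\lesssim\varepsilon^{-2/5}(\varepsilon+\|U\|)\|U\|.$$

For two elements satisfying the constraint, the same argument gives

$$\|\mathcal N(U)-\mathcal N(\tilde U)\|_E\lesssim\varepsilon^{-2/5}(\varepsilon+\|U\|+\|\tilde U\|)\|U-\tilde U\|.$$

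Also $\|F_0\|_E\lesssim\varepsilon$. By Proposition 6 and the contraction principle, (14) has a unique solution with $\|U\|\le\varepsilon^{1/2}$. It satisfies

$$\|U\|+|b|\lesssim\varepsilon,\qquad\|\mathcal N(U)\|_E\lesssim\varepsilon^{8/5}.$$

Local compactness and uniqueness show that $b=b(\varepsilon,l)$ is continuous. It remains to arrange $b=0$.

Divide (14) by $\varepsilon$, and let $\varepsilon\to0$ and $l\to\bar l$ along a subsequence. The limit solves (9), with $\bar l/2$ as the coefficient of $\operatorname{sgn}(x)\sqrt{|x|}$ and with oscillatory coefficient

$$\bar b=\lim\big(b/\varepsilon+B\varepsilon^{-2i\mu}\big).$$

Fix one such limit with $\bar l=1$ and call its coefficient $b_*$. By Lemma 4, $b_*\ne0$. Subtract $\bar l$ times this solution from any other limit and apply Lemma 4 again. This gives $\bar b=\bar l\,b_*$. Therefore

$$\frac{b(\varepsilon,l)}{\varepsilon b_*}=l-l_*e^{i\vartheta}+o(1),\qquad l_*=\Big|\frac B{b_*}\Big|>0,\qquad\vartheta=\arg\frac B{b_*}-2\mu\log\varepsilon, \tag{15}$$

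uniformly for bounded $l$.

For large $n$, consider the rectangle $|\vartheta-n\pi|\le\pi/4$, $|l-(-1)^nl_*|\le l_*/2$. The imaginary part of (15) has opposite signs on the two sides where $\vartheta$ is constant. The real part has opposite signs on the other two sides. By the Poincaré–Miranda theorem, $b$ vanishes somewhere in the rectangle.

At this zero, (15) gives $\vartheta=n\pi+o(1)$ and $l=(-1)^nl_*+o(1)$. We have solved (2), and $\lambda=1+\varepsilon l$ has the stated asymptotics.

### 5.4 Properties of the profile

The perturbation $\ell x+\varphi$ vanishes at $x_\varepsilon$, is $C^1$-small near that point, and is uniformly $o(\rho^{1/2}+\rho)$. So $x_\varepsilon$ is the only zero of $V$.

Put $\Omega=\Theta'$. Since $\Omega(x_\varepsilon)$ is close to $1$, differentiating (2) gives $V'(x_\varepsilon)=\lambda$. The equation $\Theta'=\lambda\Theta/V$ then gives $\Omega>0$ everywhere. The bound on $V$ in (3) follows from $U\in\mathbb X$. Integrating $\Theta'/\Theta=\lambda/V$ gives the bound on $\Theta$.

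Away from $x_\varepsilon$, smoothness follows by bootstrapping (2). Suppose $\Omega\in H^j$ near $x_\varepsilon$, with $j\ge N$, and let $h$ be $\Omega^{(j)}$ times a cutoff with small support. Then

$$Vh'+((j+1)V'-\lambda)h+\Omega Hh\in H^1.$$

Outside a small interval we may modify the coefficients so that $|V'-\lambda|\le\lambda/10$ and $\Omega$ has compact support. Apply $J_r=\partial(1+r\partial)^{-1}$ and pair with $J_rh$. We have $[J_r,V\partial]=(1+r\partial)^{-1}V'J_r$, and the commutators of $J_r$ with $V'$ and $\Omega$ are bounded uniformly in $r$. Treating the Hilbert term as in Lemma 5, we get

$$\big((j+\tfrac12)\inf V'-\lambda-\sup V'\big)\|J_rh\|_{L^2}^2\le C(1+\|J_rh\|_{L^2}).$$

The coefficient is positive. Letting $r\downarrow0$ gives $h\in H^1$, and induction gives $\Omega\in C^\infty$. This proves Theorem B. ∎

## 6. Proof of Theorem A

Fix a profile with $\lambda<1$ and translate it so that $V(0)=0$. Let $\alpha=\lambda/(1+\lambda)$. The hypothesis $\gamma<1-\alpha$ means that $\kappa:=1-\gamma(1+\lambda)>0$.

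Let $\mathcal H^k$ be the space of $f$ with $\langle x\rangle^jf^{(j)}\in L^2$ for $0\le j\le k$. The operator $H$ is bounded on it, because $H$ commutes with $\partial$ and $D$. By (3) and $\alpha<\frac12$, we have $\Omega\in\mathcal H^3$.

We use the standard local theory given by the energy method (see [2]). Data in $H^\infty$ give a unique $H^\infty$ solution, depending smoothly on parameters. It continues as long as $\|\theta_x\|_\infty+\|\Lambda\theta\|_\infty$ stays bounded. For $C_c^\infty$ data, differentiating the family $\theta(rx,rt)$ in $r$ shows that $\theta_x$ is also smooth in time with values in every $\mathcal H^k$.

Let $X(t)$ be the particle trajectory starting at $0$. Put $T=e^{-s_0}$, $T-t=e^{-s}$, and

$$\Omega(x)+f(x,s)=e^{-s}\,\theta_x\big(X(t)+e^{-(1+\lambda)s}x,\,t\big).$$

With $\varphi=\int_0^xHf$, equation (1) gives

$$f_s=\mathcal Lf+\mathcal F,\qquad\mathcal Lf=\lambda f-(Vf+\Omega\varphi)',\qquad\mathcal F=-(\varphi f)'-\nu e^{-\kappa s}\Lambda^\gamma(\Omega+f).$$

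**Step 1: the linear part.** For $k=1,2$, use the equivalent norm

$$\|f\|_k^2=\int f^2+\int a_k^2|f^{(k)}|^2,\qquad a_k=\langle x\rangle^ke^{-A},$$

with a bounded smooth $A$ to be chosen. Integration by parts gives

$$\langle\mathcal Lf,f\rangle_k=-\frac{1-\lambda}2\int f^2-\int d_k\,a_k^2|f^{(k)}|^2+q_k(f),$$

where

$$d_k=(k+\tfrac12)V'-\lambda-\frac{kxV}{\langle x\rangle^2}+VA'.$$

The form $q_k$ is compact on $\mathcal H^k$. Its lower-order terms have coefficients that decay relative to the weights, by (3), and $\varphi/\langle x\rangle\in L^2$ by Hardy's inequality. Its only top-order term is $-\int a_k^2\Omega f^{(k)}Hf^{(k)}$. The far part of this term is small because $\Omega\to0$. The remaining part is a commutator form with smooth kernel.

For $A=0$ we have $d_k(0)=(k-\frac12)\lambda>0$ and $d_k(\pm\infty)=(1-\lambda)/2>0$. Also $xV>0$ for $x\ne0$. So we can choose a compactly supported $A'$, with $xA'\ge0$, such that $\inf d_k>0$. For some $\sigma>0$,

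$$\langle\mathcal Lf,f\rangle_k\le-2\sigma\|f\|_k^2+q_k(f)\le-\sigma\|f\|_k^2+C\|f\|_{L^2}^2. \tag{16}$$

On $\mathcal H^1$, $\mathcal L$ is a bounded perturbation of $-V\partial$, so it generates a $C_0$ semigroup. By (16), it is a compact perturbation of a generator with growth bound at most $-2\sigma$. Its essential growth bound is therefore at most $-2\sigma$. Consequently its spectrum in $\operatorname{Re}z\ge-\sigma$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly [15, §V.3].

Choose $0<\delta<\min(\sigma,\kappa)$ so that no eigenvalue has real part $-\delta$. Then there are a finite-rank spectral projection $\Pi$, a Euclidean norm $|\cdot|$ on its range, and numbers $\delta_1<\delta<\delta_2$, such that

$$\|e^{s\mathcal L}(1-\Pi)\|\le Ce^{-\delta_2s},\qquad\mathcal Ly\cdot y\ge-\delta_1|y|^2\quad(y\in\operatorname{ran}\Pi). \tag{17}$$

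**Step 2: the remainder.** For $\|f\|_2\le1$,

$$\|\mathcal F\|_1\lesssim\|f\|_2^2+e^{-\kappa s},\qquad\langle\mathcal F,f\rangle_2\le C\|f\|_2^3+Ce^{-\kappa s}\|f\|_2. \tag{18}$$

For the quadratic term, note that $\varphi/\langle x\rangle$, $\varphi'$, $f$ and $\langle x\rangle f'$ are pointwise $O(\|f\|_2)$. The term $\varphi f'''$ is integrated by parts.

For the dissipation, $D\Lambda^\gamma=\Lambda^\gamma(D-\gamma)$ shows that $\Lambda^\gamma:\mathcal H^{k+1}\to\mathcal H^k$ is bounded. With $h=\langle x\rangle^2f''$, it also gives

$$\langle x\rangle^2(\Lambda^\gamma f)''=\Lambda^\gamma\big(h-2\gamma Df+\gamma(\gamma+1)f\big).$$

Finally, $\int e^{-2A}h\Lambda^\gamma h\ge-C\|h\|_{L^2}^2$, because $[\Lambda^\gamma,e^{-A}]$ is bounded on $L^2$ for $\gamma<1$. This proves (18).

**Step 3: initial data.** Derivatives of $C_c^\infty$ functions are dense in $\mathcal H^1$. So there is a linear map $J$ from $\operatorname{ran}\Pi$ into this subspace with $\Pi J=I$.

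Let $\chi\ge0$ be a cutoff equal to $1$ on $[-1,1]$. Put

$$\Theta_R=\chi(x/R)(\Theta+C_1R^\alpha),\qquad f_R=\Theta_R'-\Omega,$$

with $C_1$ so large that $\Theta+C_1R^\alpha\ge R^\alpha$ on the support of $\chi(x/R)$. By (3), $\|f_R\|_2\lesssim R^{\alpha-1/2}$. Given $s_0$, take $R$ so large that $\|f_R\|_2\le e^{-\delta s_0}$. For $y\in\operatorname{ran}\Pi$ with $|y|\le e^{-\delta s_0}$, set

$$f(s_0)=f_R+J(y-\Pi f_R).$$

Then $\Pi f(s_0)=y$ and $\|f(s_0)\|_2\lesssim e^{-\delta s_0}$. For large $R$, the function $\Omega+f(s_0)$ is the derivative of a nonnegative $C_c^\infty$ function. Undoing the scaling defines $\theta_0$.

**Step 4: trapping.** Suppose that $|\Pi f|\le e^{-\delta s}$ and $\|f\|_2\le Me^{-\delta s}$ on $[s_0,s_1]$. If $s_0$ is large in terms of $M$, then (18) makes $e^{\delta s}\|\mathcal F\|_1$ as small as we wish.

Duhamel's formula and (17) give $\|f\|_1\le Ce^{-\delta s}$, with $C$ independent of $M$. Then (16) and (18) give

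$$\frac d{ds}\|f\|_2^2\le-2\sigma\|f\|_2^2+Ce^{-2\delta s}.$$

So $\|f\|_2\le C'e^{-\delta s}$, with $C'$ independent of $M$. Take $M=2C'$. By continuity, the solution exists and satisfies this bound for as long as $|\Pi f|\le e^{-\delta s}$.

When $|\Pi f|=e^{-\delta s}$, (17) gives $\frac d{ds}\big(e^{2\delta s}|\Pi f|^2\big)>0$. If every $y$ led to an exit, the exit time $s_*(y)$ would therefore be continuous, and equal to $s_0$ on the boundary sphere. The map

$$y\mapsto e^{\delta(s_*-s_0)}\Pi f(s_*)$$

would then retract a ball onto its boundary, which is impossible. Hence, for some $y$,

$$\|f(s)\|_2\le Me^{-\delta s}\qquad\text{for all }s\ge s_0.$$

**Step 5: conclusion.** This solution is smooth on $[0,T)$, and $f$ and $Hf$ tend to $0$ uniformly. Therefore

$$(T-t)\|\theta_x\|_\infty\to\|\Omega\|_\infty,\qquad(T-t)\min\Lambda\theta\to-\max H\Omega.$$

We have $\max H\Omega>0$, because $\Omega>0$, $H\Omega\not\equiv0$ and $\int\Omega H\Omega=0$. Finally, with $r=(T-t)^{1+\lambda}$,

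$$\theta(X(t)+r,t)-\theta(X(t),t)=r^\alpha\big(\Theta(1)+o(1)\big),\qquad\Theta(1)>0.$$

So every $C^\beta$ seminorm with $\beta>\alpha$ diverges. ∎
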